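\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ME}{\mathcal{ME}}
\newcommand{\Id}{\mathrm{Id}}

\title[Boundedness and stability of blow-up for NLS]
{Far above the threshold:\\ boundedness of global solutions and stability of blow-up
in the slightly supercritical focusing NLS equation}
\author{Claude}
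\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing nonlinear Schr\"odinger equation $i\partial_tu+\Delta u+|u|^{p-1}u=0$ on $\R^N$, $N\ge1$, with critical index $0<s_c<1$, two basic questions have been open away from the ground state threshold. Are global solutions bounded in $H^1$? Is finite time blow-up stable? We answer both affirmatively when $s_c$ is small, for all $H^1$ data of scale-invariant size at most $\frac12 s_c^{-\theta}$, where $\theta=\theta(N)>0$. No symmetry, decay or closeness to a soliton is assumed, and the mass-energy may be $s_c^{-\theta/(2s_c)}$ times that of the ground state. For $s_c=0$ both statements can fail. They follow from a universal bound on the gradient in terms of the mass, the energy and the distance to the ends of the lifespan. As a consequence, scattering and blow-up are separated by bounded global solutions that do not scatter.
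\end{abstract}

\maketitle

\section{Introduction}

We study $H^1$ solutions of the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad (x,t)\in\R^N\times\R,\qquad u(0)=u_0 .
\end{equation}
Their mass and energy,
$$
M[u]=\int|u|^2,\qquad E[u]=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1},
$$
do not depend on time. If $u$ is a solution, so is $u_L(x,t)=L^{2/(p-1)}u(Lx,L^2t)$, and
$$
M[u_L]=L^{-2s_c}M[u],\qquad E[u_L]=L^{2-2s_c}E[u],\qquad s_c=\frac N2-\frac2{p-1}.
$$
We assume $0<s_c<1$. Then \eqref{NLS} is locally well-posed in $H^1$. If the maximal time of existence $T_+(u)$ is finite, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T_+(u)$; see \cite{Ca03}.

\subsection{Scattering, blow-up and the threshold}
Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$. We use two scale-invariant quantities:
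$$
\ME=\frac{M[u]^{(1-s_c)/s_c}E[u]}{M[Q]^{(1-s_c)/s_c}E[Q]},\qquad
\Theta[f]=M[f]^{1-s_c}\|\nabla f\|_{L^2}^{2s_c}.
$$
Below the threshold $\ME=1$ the following is known.

\begin{theorem}[\cite{HR08,DHR,FXC,Gu,Ya,LY}]\label{T:known}
Let $u_0\in H^1$ and $\ME<1$.
\begin{enumerate}
\item If $\Theta[u_0]<\Theta[Q]$, then $u$ is global and scatters.
\item If $\Theta[u_0]>\Theta[Q]$, then $T_+(u)<\infty$, provided that $xu_0\in L^2$, or that $N\ge2$ and $s_c\le\frac12$.
\end{enumerate}
\end{theorem}

The last case is due to Yang \cite{Ya} and Liu and Yang \cite{LY}. It rules out the global unbounded solutions left open by Holmer and Roudenko \cite{HR10} below the threshold.

Much less is known for $\ME>1$. Nakanishi and Schlag \cite{NS} classified the radial solutions of the 3d cubic equation with $\ME<1+\epsilon$. Duyckaerts and Roudenko \cite{DR} reached arbitrarily large $\ME$ for finite variance data whose variance has a sufficiently large initial derivative. They also gave sufficient conditions for blow-up, extending \cite{HPR}. For small $s_c$, Merle, Rapha\"el and Szeftel \cite{MRS10} constructed an open set of self-similar blow-up solutions near $Q$. For general large data, two questions come before any classification.
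\begin{itemize}
\item[(Q1)] Is every solution with $T_+(u)=+\infty$ bounded in $H^1$ as $t\to+\infty$?
\item[(Q2)] Is the set of data with $T_+(u)<\infty$ open in $H^1$?
\end{itemize}
Both ask whether a solution can come arbitrarily close to collapse and then recover. Boundedness is a hypothesis in results towards soliton resolution such as \cite{Ta,Ji}. For the heat and Klein--Gordon equations, a priori bounds of this kind are classical \cite{CL,Gi,Ca85}. For NLS they fail when $s_c=0$: the minimal mass blow-up solution is a limit of global solutions by \cite{We}, and Martel and Rapha\"el \cite{MaR} constructed global unbounded solutions of the 2d cubic equation.

\subsection{A universal bound and its consequences}
The main result is the following estimate. It has the form of the universal bounds known for parabolic equations \cite{PQS}.

\begin{theorem}\label{T:univ}
For every $N\ge1$ there exist $\theta>0$ and $s_0>0$ such that the following holds when $0<s_c\le s_0$. Let $u\not\equiv0$ be an $H^1$ solution of \eqref{NLS} on $[t_0-T,t_0+T]$, and let
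$$
\omega=\max\Big(\frac{E[u]}{M[u]},\frac1T\Big).
$$
If $M[u]\,\omega^{s_c}\le s_c^{-\theta}$, then
\begin{equation}\label{univ}
\|\nabla u(t_0)\|_{L^2}^2\le \exp\big(s_c^{-4/5}\big)\,M[u]\,\omega .
\end{equation}
\end{theorem}

In the statements below, $\theta$ and $s_0$ are those of Theorem \ref{T:univ}, with $s_0$ decreased if necessary, and
$$
\cO=\big\{u_0\in H^1(\R^N):\ \Theta[u_0]<\tfrac12s_c^{-\theta}\big\}.
$$

\begin{theorem}\label{T:dich}
Let $0<s_c\le s_0$ and let $u\not\equiv0$ be an $H^1$ solution of \eqref{NLS}.

\noindent{\bf Part 1} (Boundedness). Assume $M[u]^{1-s_c}\max(E[u],0)^{s_c}\le s_c^{-\theta}$ and $T_+(u)=+\infty$. Then $u$ is bounded in $H^1$ on $[0,+\infty)$, and for all large $t$,
$$
\|\nabla u(t)\|_{L^2}^2\le\exp\big(s_c^{-4/5}\big)\max\big(E[u],M[u]/t\big).
$$

\noindent{\bf Part 2} (Blow-up). Assume $u_0\in\cO$. Then $T_+(u)<\infty$ if and only if
\begin{equation}\label{crit}
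\|\nabla u(t)\|_{L^2}^2>e^{1/s_c}\|\nabla u_0\|_{L^2}^2\quad\text{for some }t\in[0,T_+(u)).
\end{equation}
For any such $t$, one has $T_+(u)\le t+M[u]/\|\nabla u_0\|_{L^2}^2$.
\end{theorem}

\begin{corollary}\label{C:three}
Let $0<s_c\le s_0$. Then $\cO$ is the disjoint union of three sets:
\begin{enumerate}
\item the set $\cO_{sc}$ of data that scatter forward in time, which is open;
\item the set $\cO_{Bup}$ of data with $T_+(u)<\infty$, which is open;
\item a relatively closed set $\cO_{tr}$ of data whose solutions are global and bounded in $H^1$ for $t\ge0$, and do not scatter.
\end{enumerate}
Every connected subset of $\cO$ that meets $\cO_{sc}$ and $\cO_{Bup}$ also meets $\cO_{tr}$.
\end{corollary}

\begin{remark}
These are large data results. The quantity $\Theta[Q]$ stays bounded as $s_c\to0$, so Part 1 covers all solutions with $\ME\le s_c^{-\theta/(2s_c)}$. Any given bounded subset of $H^1$ lies in $\cO$ once $p$ is close enough to $1+\frac4N$.
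\end{remark}

\begin{remark}
It is observed in \cite{DR} that the scattering criterion proved there is eventually satisfied by every scattering solution of finite variance. Condition \eqref{crit} is a counterpart for blow-up: it is sufficient, and every blow-up solution in $\cO$ eventually satisfies it.
\end{remark}

\begin{remark}
We do not settle (Q1) and (Q2) in full. They remain open when $s_c$ is not small, for instance for the 3d cubic equation. For a fixed small $s_c$, they remain open beyond the size $s_c^{-\theta}$. For $N\ge2$, some size restriction is necessary in Theorem \ref{T:univ} itself. Indeed, the collapsing rings of \cite{MRS14} satisfy $(T_+-t)\|\nabla u(t)\|_{L^2}^2\to\infty$.
\end{remark}

\subsection{Outline of the proof}
A nonlinear structure of width $L$ carries a mass at least of order $L^{2s_c}$. We show that the mass concentrated at scale $L$ decays faster than this as $L\to0$. If it did not, then at some scale it would be almost independent of $L$. At a time when this mass is maximal, the solution would consist of finitely many very narrow cores and a locally small remainder. The cores have a large kinetic energy, and the virial identity makes the concentrated mass strictly convex in time. This is impossible at a maximum.

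The virial gain is only of order $s_c\|\nabla u\|_{L^2}^2$. The remainder may hide bubbles of tiny mass and huge negative energy, so the virial weight must be exact on these too, up to an error $o(s_c)$. For this we use the one-dimensional projection and logarithmic averaging of Yang \cite{Ya} (see also \cite{LY}). Claim \ref{Cl:max} and Lemma \ref{L:yang} are versions of their lemmas, and we include the short proofs. Localized virial identities go back to \cite{OT}. Scale-invariant local masses were combined with them, for radial solutions, in \cite{MeR}. The new ingredients are the maximum principle in time, the induction on scales, and Lemma \ref{L:absorb}.

Section \ref{S:weights} contains the weights and the weighted inequalities. In Section \ref{S:conc} we define the concentration functional and describe its near-maximizers. In Section \ref{S:decay} we prove that it decays from one scale to the next. The results above are deduced in Section \ref{S:proofs}, and Section \ref{S:examples} gives examples.

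\section{Virial weights and weighted inequalities}\label{S:weights}

We write $s=s_c\le\frac14$. The letter $C$ denotes constants that depend only on $N$, and $\cM$ is the uncentered maximal operator. For $u\in H^1$ we set
$$
\rho=|u|^2,\qquad K=\int|\nabla u|^2,\qquad P=\int|u|^{p+1}.
$$
We use the exponents
$$
q=\frac{p+1}2,\qquad r=1+\frac1N,\qquad \beta=\frac{(1-2s)(p-1)}2\ge\frac1N,
$$
and the parameters
\begin{gather*}
A=s^{-\theta},\qquad \eps=A^{-1},\qquad \gamma=s^{3/4},\qquad \tau=R=s^{-2},\qquad \lambda=s^{-3},\\
n=\frac{\log A}{8s},\qquad \kappa_1=s^{-6},\qquad \kappa_2=e^n\kappa_1 .
\end{gather*}
The notation $X\preceq Y$ means $X\le CA^CY$. Finitely many such exponents occur, and none depends on $\theta$. We fix $\theta$ so small that all the factors $A^C$ are at most $s^{-1/100}$, and then take $s_0$ small. In particular
$$
s^{6/5}\le \frac1n=o(s),\qquad \kappa_2^{2s}\le2A^{1/4},\qquad \lambda^{2sr}\le1+Cs\log\frac1s .
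$$

Call a real function $\Phi\in W^{2,\infty}(\R^N)$ \emph{admissible} if multiplication by $\nabla\Delta\Phi$ is bounded from $H^1$ to $L^2$. If $\Phi$ is admissible and $u$ solves \eqref{NLS}, then $t\mapsto\int\Phi\rho(t)$ is $C^2$, with second derivative
\begin{equation}\label{vir}
\cV[\Phi]=4\operatorname{Re}\int\nabla^2\Phi(\nabla u,\nabla\bar u)-k_p\int\Delta\Phi\,|u|^{p+1}-\int\Delta^2\Phi\,\rho .
\end{equation}
Here $k_p=\frac{2(p-1)}{p+1}$, and the last term means $\int\nabla\Delta\Phi\cdot\nabla\rho$. For smooth $\Phi$ this is the usual virial identity. The general case follows by mollifying $\Phi$, since translations are continuous on $H^1$.

\subsection{A Gagliardo--Nirenberg inequality}

\begin{lemma}\label{L:GN}
Let $f\in H^1$. If $\int_{B(y,\ell)}|f|^2\le m\,\ell^{2s}$ for all $y$ and $\ell$, then
\begin{equation}\label{GN}
\int|f|^{p+1}\le Cm^{\frac{p-1}2}\int|\nabla f|^2 .
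\end{equation}
Let $a\ge0$ be bounded and Lipschitz, and $a_0>0$. If the hypothesis holds for $\one_{\{a\ge a_0/2\}}f$ in place of $f$, then
\begin{equation}\label{GNw}
\int_{\{a\ge a_0\}}a^2|f|^{p+1}\le Cm^{\frac{p-1}2}\int\big(a^2|\nabla f|^2+|\nabla a|^2|f|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We use Hedberg's argument \cite{He}. Comparing $f(x)$ with its mean on $B(x,\ell)$ gives
$$
|f(x)|\le C\ell\,\cM(\nabla f)(x)+Cm^{1/2}\ell^{-2/(p-1)}.
$$
Optimizing in $\ell$, we get $|f|^{p+1}\le Cm^{(p-1)/2}(\cM\nabla f)^2$, and \eqref{GN} follows.

For \eqref{GNw}, let $\psi$ be a cutoff equal to $1$ on $[1,2]$ and supported in $[\frac12,4]$. Apply \eqref{GN} to $\psi(a/a_l)f$, where $a_l=2^la_0$. Multiply by $a_l^2$ and sum over $l\ge0$.
\end{proof}

\subsection{The one-dimensional weight}
For $\sigma\ge0$ with $\sqrt\sigma\in H^1(\R)$, let
$$
T_h\sigma(y)=2\int_0^1(1-t)\sigma(y+th)\,dt,\qquad \sigma^*=\sup_{h\ne0}T_h\sigma,\qquad \Lambda_\sigma=\cM\big((\sqrt\sigma)'\big).
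$$
Then $\sigma\le\sigma^*\le\|\sigma\|_{L^\infty}$. Since $\sigma^*\le2\cM\sigma$, we also have
\begin{equation}\label{weak}
|\{\sigma^*>t\}|\le C\|\sigma\|_{L^1}/t .
\end{equation}

\begin{claim}\label{Cl:max}
The function $\sigma^*$ is locally absolutely continuous, and
$$
|\sigma'|+|(\sigma^*)'|\le C\sqrt{\sigma^*}\,\Lambda_\sigma\quad\text{a.e.}
$$
\end{claim}

\begin{proof}
The bound on $\sigma'$ is clear. Integrating by parts, and using $\int_0^1\sigma(y+th)\,dt\le2T_{2h}\sigma(y)$, we find
\begin{align*}
|(T_h\sigma)'(y)|&=\frac2{|h|}\Big|\int_0^1\big(\sigma(y+th)-\sigma(y)\big)\,dt\Big|\\
&\le2\Lambda_\sigma(y)\int_0^1\big(\sqrt{\sigma(y+th)}+\sqrt{\sigma(y)}\big)\,dt\le C\sqrt{\sigma^*(y)}\,\Lambda_\sigma(y).
\end{align*}
The right-hand side is in $L^2$ and does not depend on $h$. Hence the bound passes to the supremum.
\end{proof}

Let $J$ be a bounded interval. For $\sigma\in L^1(J)$ define
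$$
\cG_J(\sigma)=\frac1n\int_{\kappa_1}^{\kappa_2}\ \sup_{\phi\in H^1_0(J),\ \phi''\ge-1}\Big(\int\phi\,\sigma-\frac\kappa2\int(\phi')^2\Big)\,\frac{d\kappa}\kappa .
$$
This functional is convex. Since $\|\phi\|_{L^\infty}^2\le|J|\int(\phi')^2$,
\begin{equation}\label{Gsize}
0\le\cG_J(\sigma)\le|J|\,\|\sigma\|_{L^1}^2/\kappa_1 .
\end{equation}
For $t\ge0$ we also set
$$
\eta(t)=\frac1n\int_{\kappa_1}^{\kappa_2}\one_{\{t\le\kappa\}}\frac{d\kappa}\kappa .
$$
The function $\eta$ is nonincreasing, vanishes for $t\ge\kappa_2$, and is $\frac1n$-Lipschitz in $\log t$.

\begin{lemma}\label{L:yang}
Let $\sqrt\sigma\in H^1(\R)$, with $\mu=\int\sigma<\kappa_1/2$. Assume that $\sigma$ is supported in $J$, at distance at least $1$ from its ends. Let $\vartheta=\min(1,\|\sigma\|_{L^\infty}/\kappa_1)$. Then there exists $\phi\in W^{2,\infty}(J)$ such that
\begin{equation}\label{subgr}
\cG_J(\tilde\sigma)\ge\cG_J(\sigma)+\int\phi\,(\tilde\sigma-\sigma)\qquad\text{for all }\tilde\sigma\in L^1(J).
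\end{equation}
Moreover $|\phi|+|\phi'|\le2|J|\mu/\kappa_1$, and $W=-\phi''$ belongs to $H^1(J)$ and satisfies
\begin{gather*}
0\le W\le\vartheta,\qquad |1-W-\eta(\sigma^*)|\le\frac1n,\\
|W'|\le C\Lambda_\sigma,\qquad\sqrt{\sigma^*}\,|W'|\le\frac{C\vartheta}n\Lambda_\sigma .
\end{gather*}
\end{lemma}

\begin{proof}
Fix $\kappa\in[\kappa_1,\kappa_2]$. Let $F(y)=\int_{-\infty}^y\sigma$ and $Y(y)=\frac\kappa2y^2-\int_0^yF$. Let $\hat Y$ be the convex envelope of $Y$ on $\R$, and $D=Y-\hat Y\ge0$. By Taylor's formula,
$$
Y(y+h)-Y(y)-hY'(y)=\tfrac{h^2}2\big(\kappa-T_h\sigma(y)\big),
$$
so that $\{D>0\}=\{\sigma^*>\kappa\}$. Since $\sigma^*\le2\mu/\operatorname{dist}(\cdot,\operatorname{supp}\sigma)$, the support of $D$ is a compact subset of the interior of $J$.

The envelope $\hat Y$ is $C^{1,1}$. It is affine on the components of $\{D>0\}$, and $\hat Y''=Y''$ a.e.\ on $\{D=0\}$. Hence $b=F+D'$ satisfies $b'=\kappa w_\kappa$, where
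$$
w_\kappa=1\ \text{ on }\{\sigma^*>\kappa\},\qquad w_\kappa=\sigma/\kappa\ \text{ on }\{\sigma^*\le\kappa\}.
$$
In particular $0\le b\le\mu$.

Define $\phi_\kappa\in H^1_0(J)$ by $\kappa\phi_\kappa'=\bar b-b$, where $\bar b$ is the mean of $b$ on $J$. Then $-\phi_\kappa''=w_\kappa\le1$ and $\sigma+\kappa\phi_\kappa''=-D''$. For any $\psi\in H_0^1(J)$ with $\psi''\ge-1$,
$$
\int(\sigma+\kappa\phi_\kappa'')(\psi-\phi_\kappa)=-\int D\,(\psi''+1)\le0 .
$$
By concavity, $\phi_\kappa$ attains the supremum in the definition of $\cG_J(\sigma)$. Therefore $\phi=\frac1n\int_{\kappa_1}^{\kappa_2}\phi_\kappa\frac{d\kappa}\kappa$ satisfies \eqref{subgr} and the stated bound on $|\phi|+|\phi'|$. Also $0\le W\le\vartheta$, because $w_\kappa\le\min(1,\sigma^*/\kappa)$.

With $\hat\sigma=\min(\max(\sigma^*,\kappa_1),\kappa_2)$, integration in $\kappa$ gives
$$
nW=\log\frac{\hat\sigma}{\kappa_1}+\sigma\Big(\frac1{\hat\sigma}-\frac1{\kappa_2}\Big).
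$$
The first term equals $n(1-\eta(\sigma^*))$, and the second lies in $[0,1]$. Differentiating and using Claim \ref{Cl:max}, we get $n|W'|\le C\sqrt{\sigma^*}\Lambda_\sigma/\max(\sigma^*,\kappa_1)$. This gives the last two bounds.
\end{proof}

\subsection{The potential energy left over by the weight}
For a unit vector $e$ and $f\in L^1(\R^N)$, let $\sigma_e[f](y)=\int_{\{x\cdot e=y\}}f$ be the marginal of $f$. If $v\in H^1$ and $\sigma=\sigma_e[|v|^2]$, then $\sqrt\sigma\in H^1(\R)$ and
\begin{equation}\label{marg}
\|\sigma\|_{L^\infty}\le\|v\|_{H^1}^2,\qquad \|\Lambda_\sigma\|_{L^2}\le C\|\nabla v\|_{L^2}.
\end{equation}

\begin{lemma}\label{L:absorb}
Let $u\in H^1$, and let $0\le a\le1$ be Lipschitz and supported in a cube $\Omega$. Let $a_0=s^{3/5}$ and
$$
\mu=\int\big(a^2+\one_{\{a\ge a_0/2\}}\big)\rho,\qquad \nu=\big(\mu^{1-2s}A^{1/4}\big)^{\frac{p-1}2},\qquad I=\int|\nabla a|^2\rho .
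$$
Choose orthonormal coordinates $x_j=x\cdot e_j$, and let $g_j=(\sigma_{e_j}[a^2\rho])^*(x_j)$. Then
$$
\sum_j\int a^2\eta(g_j)|u|^{p+1}\le C\nu\sum_j\int a^2\eta(g_j)|\partial_ju|^2+C\nu I+\frac Cn(\nu K_\Omega+P_\Omega),
$$
where $K_\Omega=\int_\Omega|\nabla u|^2$ and $P_\Omega=\int_\Omega|u|^{p+1}$.
\end{lemma}

\begin{proof}
We may assume that $v=au$ is nonzero. Note that $\|\nabla v\|_{L^2}^2\le2K_\Omega+2I$. Write $\sigma_j=\sigma_{e_j}[|v|^2]$ and $g=\max_jg_j$.

\emph{Step 1. The common weight $\eta(g)$.} Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\kappa\in[\kappa_1,\kappa_2]$ let $f=\zeta(g/\kappa)u$, which is in $H^1$ by Claim \ref{Cl:max} and \eqref{marg}. Since $\sigma_1\le2\kappa$ wherever $f\neq0$,
$$
\int_{B(y,\ell)\cap\{a\ge a_0/2\}}|f|^2\le\min\big(\mu,16\kappa\ell/a_0^2\big)\le C\mu^{1-2s}A^{1/4}\ell^{2s}.
$$
By Claim \ref{Cl:max} and $\sigma_j\le g_j$,
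$$
\int a^2\rho\,|\nabla\zeta(g/\kappa)|^2\le C\sum_j\int_{\{\kappa\le\sigma_j^*\le2\kappa\}}\Lambda_{\sigma_j}^2 .
$$
Thus \eqref{GNw} yields
$$
\int_{\{a\ge a_0,\ g\le\kappa\}}a^2|u|^{p+1}\le C\nu\Big(\int_{\{g\le2\kappa\}}a^2|\nabla u|^2+I+\sum_j\int_{\{\kappa\le\sigma_j^*\le2\kappa\}}\Lambda_{\sigma_j}^2\Big).
$$
Average this against $\frac{d\kappa}{n\kappa}$. Using \eqref{marg}, and $a_0^2\le\frac1n$ on the set $\{a<a_0\}$, we obtain
\begin{equation}\label{step1}
\int a^2\eta(g)|u|^{p+1}\le C\nu\Big(\int a^2\eta(g)|\nabla u|^2+I+\frac{K_\Omega}n\Big)+\frac{P_\Omega}n .
\end{equation}
Since $\eta(g)\le\eta(g_j)$ for each $j$, the right-hand side has the required form. This proves the lemma for $N=1$.

\emph{Step 2. Comparison of the directions, $N\ge2$.} We have
$$
0\le\eta(g_j)-\eta(g)\le\frac1n\sum_{l\ne j}L_{jl},\qquad L_{jl}=\one_{\{g_j\le\kappa_2\}}\log_+\frac{g_l}{g_j}.
$$
Note that $\beta=2-\frac{(N-1)(p-1)}2<1$. For $f\in H^1(\R^{N-1})$ and a measurable set $B\subset\R$,
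\begin{equation}\label{slice}
\int_{\{x_l\in B\}}|f|^{p+1}\le C|B|^\beta\|f\|_{L^2}^{p-1}\|\nabla f\|_{L^2}^2 .
\end{equation}
To see this, let $f_\xi$ be the Littlewood--Paley piece of $f$ at the dyadic frequency $\xi$. H\"older's inequality in $x_l$ and Bernstein's inequality give
$$
\|f_\xi\|_{L^{p+1}(\{x_l\in B\})}\le C|B|^{\frac\beta{p+1}}\xi^{1/q}\|f_\xi\|_{L^2}.
$$
As $0<1/q<1$, summation over $\xi$ gives \eqref{slice}.

Fix $x_j$ with $t=g_j\le\kappa_2$, and let $f$ be the restriction of $v$ to this slice. Then $\|f\|_{L^2}^2\le t$. Apply \eqref{slice} with $B=\{\sigma_l^*>2^it\}$ for $i\ge0$. By \eqref{weak} and $\frac{p-1}2-\beta=s(p-1)$,
\begin{align*}
\int_{\R^{N-1}}L_{jl}^q|f|^{p+1}&\le C\sum_{i\ge0}(i+1)^q\Big(\frac\mu{2^it}\Big)^\beta t^{\frac{p-1}2}\|\nabla f\|_{L^2}^2\\
&\le C\mu^\beta\kappa_2^{s(p-1)}\|\nabla f\|_{L^2}^2\le C\nu\|\nabla f\|_{L^2}^2 .
\end{align*}
Integrating in $x_j$ and using H\"older's inequality, we get
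$$
\int L_{jl}\,a^2|u|^{p+1}\le\Big(\int L_{jl}^q|v|^{p+1}\Big)^{1/q}P_\Omega^{1-1/q}\le C\nu(K_\Omega+I)+P_\Omega .
$$
Together with \eqref{step1}, this proves the lemma.
\end{proof}

\section{The concentration functional}\label{S:conc}

Fix a smooth nonincreasing function $G:[0,\infty)\to[0,1]$ such that $G(t)=1-t^4$ for $t\le\frac12$, $G(t)=0$ for $t\ge2$, and $\int_0^\infty tG(t)\,dt=1$. Let $\varphi(x)=\int_{|x|}^\infty tG(t)\,dt$. This function is smooth, radially nonincreasing and supported in $\{|x|\le2\}$, where
\begin{equation}\label{phi}
1-\tfrac12|x|^2\le\varphi(x)\le1-C^{-1}|x|^2 .
\end{equation}
For a finite set $S\subset\R^N$, let
$$
\varphi_S(x)=\max_{y\in S}\varphi(x-y),\qquad \varphi_{S,\lambda}(x)=\max_{y\in S}\varphi\Big(\frac{x-y}\lambda\Big),\qquad U_S=\bigcup_{y\in S}B(y,2).
$$
Both functions are zero if $S=\emptyset$. We also let $d_S=\one_{U_S}\operatorname{dist}(\cdot,S)^2$.

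For $\alpha\in\mathbb Z^N$ let $\Omega_\alpha=R\alpha+[-R,R]^N$ and $m_\alpha=\int_{\Omega_\alpha}\rho$.

To control mass that is split into many small pieces, we use
$$
Z_t(\rho)=t^{1/2}\int z_t^{\,r},\qquad z_t=e^{t\Delta}\rho .
$$
The functional $Z_t$ is convex in $\rho$. It is also nondecreasing in $t$, a known form of heat flow monotonicity \cite{BCCT}. Indeed, the Li--Yau inequality $\Delta\log z_t\ge-\frac N{2t}$ (see \cite{LiY}) gives
\begin{equation}\label{heat}
\frac d{dt}\int z_t^r=-r(r-1)\int z_t^{r-2}|\nabla z_t|^2=(r-1)\int z_t^r\,\Delta\log z_t\ge-\frac1{2t}\int z_t^r .
\end{equation}
This computation is valid for compactly supported $\rho$, and the monotonicity follows in general by density. The usual bounds on the heat kernel, together with $Z_{t/2}\le Z_t$, give
\begin{equation}\label{Zfacts}
Z_t\le C\|\rho\|_{L^1}^r,\qquad \|z_t\|_{L^\infty}\le Ct^{-N/2}Z_t^{1/r},\qquad \sum_\alpha m_\alpha^r\le CZ_{R^2}.
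\end{equation}

The \emph{concentration functional} is
$$
\cF(\rho)=\sup_S\cF(\rho,S),\qquad\cF(\rho,S)=\int\varphi_S\,\rho-\eps\,\#S+Z_\tau(\rho).
$$
We write $\rho_L(x)=L^{N-2s}\rho(Lx)$, which is the scaling of $|u|^2$ under $u\mapsto u_L$. The next proposition describes $u$ when $\cF$ does not decay from the scale $\lambda$ to the scale $1$.

\begin{proposition}\label{P:structure}
Let $u\in H^1$ and $A^{-1}\le\Gamma\le A^3$. Assume $\cF(\rho_\lambda)\le\Gamma$. Then
\begin{equation}\label{apriori}
\cF(\rho)\le(1+\gamma)\Gamma,\qquad Z_\tau(\rho)+\sum_\alpha m_\alpha^r\le C\Gamma .
\end{equation}
Assume furthermore that $\cF(\rho,S)\ge(1-2\gamma)\Gamma$, and let $V_S=\int d_S\,\rho$. Then:
\begin{enumerate}
\item distinct points of $S$ are at distance greater than $4$;
\item $V_S\preceq\gamma$;
\item $\int_{\Omega_\alpha\setminus U_S}\rho\le4\eps$ for every $\alpha$;
\item $V_S+s^4\preceq s^{3/2}K$.
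\end{enumerate}
\end{proposition}

\begin{proof}
By a change of variables, the hypothesis says that for every finite set $S'$,
$$
\lambda^{-2s}\int\varphi_{S',\lambda}\,\rho-\eps\,\#S'+\lambda^{-2sr}Z_{\lambda^2\tau}(\rho)\le\Gamma .
$$
The choice $S'=\emptyset$ gives $Z_{\lambda^2\tau}\le2\Gamma$. The second bound in \eqref{apriori} follows from monotonicity and \eqref{Zfacts}. If $\#S'\preceq1$, then $(\lambda^{2sr}-1)(\Gamma+\eps\#S')\le\gamma\Gamma$, and therefore
\begin{equation}\label{coarse}
\int\varphi_{S',\lambda}\,\rho-\eps\,\#S'+Z_{\lambda^2\tau}(\rho)\le(1+\gamma)\Gamma .
\end{equation}

Let $S$ be any set with $\cF(\rho,S)\ge0$. The set $U_S$ is covered by $\#S$ of the cubes $\Omega_\alpha$. By H\"older's inequality,
$$
\eps\,\#S-2\Gamma\le\int_{U_S}\rho\le C(\#S)^{1-1/r}\Gamma^{1/r}.
$$
Hence $\#S\preceq1$ and $\int_{U_S}\rho\preceq1$. Since $\varphi_S\le\varphi_{S,\lambda}$, the first bound in \eqref{apriori} follows from \eqref{coarse} with $S'=S$.

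Now assume $\cF(\rho,S)\ge(1-2\gamma)\Gamma$, and let $\delta=3\gamma\Gamma\le\eps/4$. Subtracting this from \eqref{coarse}, we find that whenever $\#S'\le\#S+1$,
\begin{equation}\label{compare}
\int(\varphi_{S',\lambda}-\varphi_S)\,\rho\le\eps\,(\#S'-\#S)+\delta .
\end{equation}

(1) Suppose that $y\neq y'$ are points of $S$ with $|y-y'|\le4$. Take $S'=S\setminus\{y'\}$. Then $\varphi_{S',\lambda}\ge1-18\lambda^{-2}$ on $U_S$, so the left-hand side of \eqref{compare} is at least $-CA^C\lambda^{-2}$. The right-hand side is at most $-3\eps/4$, a contradiction.

(2) Take $S'=S$. By \eqref{phi}, $\varphi_{S,\lambda}-\varphi_S\ge C^{-1}d_S$, so $V_S\le C\delta$.

(3) Take $S'=S\cup\{R\alpha\}$. Then $\varphi_{S',\lambda}\ge\varphi_S$ everywhere. Since $R\ll\lambda$, we also have $\varphi_{S',\lambda}\ge\frac12$ on $\Omega_\alpha$. This gives (3).

(4) \emph{First case: $S\ne\emptyset$.} Let $y\in S$ and take $S'=S\setminus\{y\}$. We get $\int_{B(y,2)}\rho\ge3\eps/4$, and hence $\int_{B(y,1)}\rho\ge\eps/2$ by (2). Let $\psi$ be a cutoff equal to $1$ on $B(y,1)$ and supported in $B(y,2)$. The uncertainty principle for $\psi u$ gives $\eps^2\le CV_S(K+V_S)$. Thus $\gamma^{-1}\preceq K$, and $V_S+s^4\preceq\gamma\preceq\gamma^2K=s^{3/2}K$.

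\emph{Second case: $S=\emptyset$.} Now $V_S=0$ and $Z_\tau\ge(1-2\gamma)\Gamma$, while $Z_{16\tau}\le(1+\gamma)\Gamma$ by \eqref{coarse}. By Cauchy--Schwarz, $|\nabla z_t|^2\le4z_t\,e^{t\Delta}|\nabla u|^2$. The first equality in \eqref{heat} and \eqref{Zfacts} then give
$$
\tfrac12\tau^{-1/2}\Gamma\le\int z_\tau^r-\int z_{16\tau}^r\le C\tau\|z_\tau\|_{L^\infty}^{1/N}K\preceq\tau^{1/2}K .
$$
Hence $s^2=\tau^{-1}\preceq K$, which proves (4).
\end{proof}

\section{Decay of the concentration}\label{S:decay}

\subsection{The virial estimate}
Let $S$ be a finite set whose points are at mutual distances greater than $4$. Put $H=\Id+\nabla^2\varphi_S$. Outside $U_S$ we have $H=\Id$, and we set $h=1$. In $B(y,2)$, for $y\in S$, we write $x-y=\ell\hat x$ with $|\hat x|=1$ and set $h=1-G(\ell)$. There
$$
H=h\,\Id-\ell G'(\ell)\,\hat x\otimes\hat x .
$$
In particular $H=\ell^4(\Id+4\hat x\otimes\hat x)$ for $\ell\le\frac12$, and $h\,\Id\le H\le Ch\,\Id$ everywhere.

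Let $de$ be the uniform probability measure on the unit sphere, and let
$$
c_e(x)=N(\det H)^{-1/2}\big(e\cdot H^{-1}e\big)^{-\frac{N+2}2}.
$$
Computing in polar coordinates the covariance of the Gaussian measure with covariance matrix $H$, one finds
\begin{equation}\label{decomp}
H=\int c_e\ e\otimes e\ de .
\end{equation}

Choose $\chi_\alpha(x)=\chi(x/R-\alpha)\ge0$, smooth and supported in $\Omega_\alpha$, with $\sum\chi_\alpha^2=1$. Set
$$
c_{\alpha,e}=\chi_\alpha^2\,c_e,\qquad a_\alpha=\chi_\alpha\sqrt h .
$$
Near each $y\in S$, the function $c_e$ is positive and homogeneous of degree $4$ in $x-y$. Consequently,
\begin{equation}\label{cbounds}
\begin{gathered}
C^{-1}a_\alpha^2\le c_{\alpha,e}\le Ca_\alpha^2,\qquad\|c_{\alpha,e}\|_{W^{4,\infty}}\le C,\\
|\nabla a_\alpha|^2+|\nabla\sqrt{c_{\alpha,e}}|^2+|\nabla^2c_{\alpha,e}|\le C(R^{-2}+d_S)\one_{\Omega_\alpha}.
\end{gathered}
\end{equation}
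Let $J_{\alpha,e}$ be the interval with center $R\alpha\cdot e$ and half-length $R\sqrt N+1$. Define
$$
\cG_S(\rho)=\sum_\alpha\int\cG_{J_{\alpha,e}}\big(\sigma_e[c_{\alpha,e}\,\rho]\big)\,de .
$$
By \eqref{Gsize}, this convex functional is bounded on bounded subsets of $L^1$, so it is continuous on $L^1$. Under \eqref{apriori}, since $r\le2$,
\begin{equation}\label{GS}
0\le\cG_S(\rho)\le\frac{CR}{\kappa_1}\sum_\alpha m_\alpha^2\preceq s^4 .
\end{equation}

\begin{proposition}\label{P:virial}
Let $u$, $\Gamma$ and $S$ satisfy all the assumptions of Proposition \ref{P:structure}, and assume $E[u]\le s^4$. Then there is an admissible $\Phi$ such that for all nonnegative $\tilde\rho\in L^1$,
\begin{equation}\label{support}
\cF(\tilde\rho,S)+\cG_S(\tilde\rho)\ge\cF(\rho,S)+\cG_S(\rho)+\int\Phi\,(\tilde\rho-\rho),
\end{equation}
and
$$
\cV[\Phi]\ge\frac{4s}NK .
$$
\end{proposition}

\begin{proof}
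Since $m_\alpha\preceq1$, Lemma \ref{L:yang} applies to $\sigma_{\alpha,e}=\sigma_e[c_{\alpha,e}\rho]$ on $J_{\alpha,e}$. Let $\phi_{\alpha,e}$ and $W_{\alpha,e}$ be the resulting functions, evaluated at $x\cdot e$. Define
$$
\Phi=\varphi_S+\Phi_Z+\sum_\alpha\int c_{\alpha,e}\,\phi_{\alpha,e}\,de,\qquad\Phi_Z=r\,\tau^{1/2}e^{\tau\Delta}\big(z_\tau^{1/N}\big).
$$
Then \eqref{support} follows from \eqref{subgr} and the convexity of $Z_\tau$.

The only unbounded terms in $\nabla\Delta\Phi$ come from $c_{\alpha,e}W_{\alpha,e}'$. By \eqref{marg},
$$
\|c_{\alpha,e}W'_{\alpha,e}f\|_{L^2}\le C\|u\|_{H^1}\|f\|_{H^1(\Omega_\alpha)},
$$
so $\Phi$ is admissible.

We write $K_\alpha$ and $P_\alpha$ for the integrals of $|\nabla u|^2$ and $|u|^{p+1}$ on $\Omega_\alpha$, and we set
$$
\Pi_e=4|\partial_eu|^2-k_p|u|^{p+1},\qquad I_\alpha=\int_{\Omega_\alpha}(R^{-2}+d_S)\rho .
$$
All the errors will be bounded by a multiple of
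$$
\cE=\frac{K+P}n+V_S+A^Cs^4 .
$$

\emph{Step 1. The cores.} We have $\nabla^2\varphi_S=H-\Id$ and $|\Delta^2\varphi_S|\le Cd_S$. By \eqref{vir} and \eqref{decomp},
$$
\cV[\varphi_S]=-4K+Nk_pP+\sum_\alpha\iint c_{\alpha,e}\,\Pi_e\,dx\,de+O(V_S).
$$

\emph{Step 2. The weight $\Phi_Z$.} By \eqref{Zfacts}, $\tau^{1/2}z_\tau^{1/N}\preceq1$, so $|\nabla^2\Phi_Z|\preceq\tau^{-1}=s^2$. The fourth derivatives of the heat kernel at time $\tau$ are bounded by $C\tau^{-2}$ times the heat kernel at time $2\tau$. By H\"older's inequality,
$$
\int|\Delta^2\Phi_Z|\,\rho\le C\tau^{-2}\,\tau^{1/2}\int z_\tau^{1/N}z_{2\tau}\le C\tau^{-2}Z_\tau\preceq s^4 .
$$
Thus $\cV[\Phi_Z]=O(\cE)$.

\emph{Step 3. The one-dimensional weights.} Fix $\alpha$ and $e$, and drop them from $c$, $\phi$, $W$ and $\sigma$. We have $|\phi|+|\phi'|\le CRm_\alpha/\kappa_1$, and
\begin{align*}
\nabla^2(c\phi)&=-cW\,e\otimes e+O(|\phi|+|\phi'|),\\
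\Delta^2(c\phi)&=-cW''-4(\partial_ec)W'+O\big(W|\nabla^2c|+|\phi|+|\phi'|\big).
\end{align*}
The term $cW''$ contributes $\int cW''\rho=-\int_\R W'\sigma'$ to \eqref{vir}.

By \eqref{marg} and \eqref{cbounds}, $\|\Lambda_\sigma\|_{L^2}^2\le C(K_\alpha+I_\alpha)$. By Cauchy--Schwarz on each slice,
$$
\sigma_e[|\nabla c|\rho]\le2\sqrt\sigma\ \sigma_e\big[|\nabla\sqrt c|^2\rho\big]^{1/2}.
$$
Lemma \ref{L:yang} and Claim \ref{Cl:max} therefore give
$$
\int_\R|W'||\sigma'|+\int|W'||\nabla c|\,\rho+\int W|\nabla^2c|\,\rho\le C\vartheta\Big(\frac{K_\alpha}n+I_\alpha\Big).
$$
By \eqref{marg} again, $\vartheta\le\min\big(1,C(K_\alpha+m_\alpha)/\kappa_1\big)$. We use the second bound for the part $R^{-2}m_\alpha$ of $I_\alpha$, and the first bound elsewhere. This gives
$$
\Big|\cV[c\phi]+\int cW\,\Pi_e\Big|\le C\Big(\frac{K_\alpha}n+\int_{\Omega_\alpha}d_S\,\rho+\frac{Rm_\alpha}{\kappa_1}(K_\alpha+P_\alpha+m_\alpha)\Big).
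$$
Recall that $R/\kappa_1=s^4$, $m_\alpha\preceq1$ and $\sum m_\alpha^2\preceq1$. Hence the sum of these errors is $O(\cE)$. Steps 1--3 show that
\begin{equation}\label{sum}
\cV[\Phi]=-4K+Nk_pP+\sum_\alpha X_\alpha+O(\cE),\qquad X_\alpha=\iint c_{\alpha,e}(1-W_{\alpha,e})\,\Pi_e\,dx\,de .
\end{equation}

\emph{Step 4. Lower bound on $X_\alpha$.} Let $a=a_\alpha$ and $g_e=(\sigma_e[a^2\rho])^*(x\cdot e)$. By \eqref{cbounds}, $\sigma_{\alpha,e}^*$ and $g_e$ are comparable. Hence $|1-W_{\alpha,e}-\eta(g_e)|\le C/n$, and
$$
X_\alpha\ge\iint a^2\eta(g_e)\big(C^{-1}|\partial_eu|^2-C|u|^{p+1}\big)\,dx\,de-\frac Cn(K_\alpha+P_\alpha).
$$
We estimate the quantities $\mu$ and $\nu$ of Lemma \ref{L:absorb}. On $U_S$ we have $a^2\le Cd_S^2$, so there $a^2+\one_{\{a\ge a_0/2\}}\le Cd_S/a_0$. By (2) and (3) of Proposition \ref{P:structure},
$$
\mu\le8\eps+CV_S/a_0\le9\eps,
$$
because $V_S/a_0\preceq s^{3/20}$. Thus $\nu\le CA^{-(p-1)/8}$, which tends to $0$ with $s$. Also $\mu\le\min(1,2m_\alpha)$ and $\beta\ge1/N$, so $\nu\preceq m_\alpha^{1/N}$.

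The average over $e$ is an average over orthonormal bases of $\frac1N\sum_j$. We apply Lemma \ref{L:absorb} in each basis. Since $\nu$ is small, its first term is absorbed by the kinetic term above, and we obtain
$$
X_\alpha\ge-C\nu I_\alpha-\frac Cn(K_\alpha+P_\alpha).
$$
Here $\nu I_\alpha\le\int_{\Omega_\alpha}d_S\,\rho+CA^CR^{-2}m_\alpha^r$. By \eqref{apriori}, $\sum_\alpha X_\alpha\ge-C\cE$.

\emph{Step 5. Conclusion.} Since $P=\frac{p+1}2K-(p+1)E[u]$,
$$
-4K+Nk_pP=\frac{8s}{N-2s}K-2N(p-1)E[u].
$$
The same identity bounds $P/n$ by $\frac Cn\big(K+\max(-E[u],0)\big)$. If $E[u]<0$, the second part is absorbed by the term $-2N(p-1)E[u]$. If $E[u]\ge0$, we use $E[u]\le s^4$. In both cases \eqref{sum} and Step 4 yield
$$
\cV[\Phi]\ge\Big(\frac{8s}N-\frac Cn\Big)K-CA^C(V_S+s^4).
$$
We conclude using $1/n=o(s)$ and (4) of Proposition \ref{P:structure}.
\end{proof}

\subsection{A maximum principle in time}

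\begin{proposition}\label{P:decay}
Let $u$ be an $H^1$ solution of \eqref{NLS} on $[-\tau,\tau]$ with $E[u]\le s^4$, and let $A^{-1}\le\Gamma\le A^3$. If $\cF(\rho(t)_\lambda)\le\Gamma$ for all $|t|\le\tau$, then
$$
\cF(\rho(0))\le(1-\gamma)\Gamma .
$$
\end{proposition}

\begin{proof}
Suppose not, and choose $S$ with $\cF(\rho(0),S)>(1-\gamma)\Gamma$. By Proposition \ref{P:structure}, the points of $S$ are at mutual distances greater than $4$, so $\cG_S$ is defined. The function
$$
f(t)=\cF(\rho(t),S)+\cG_S(\rho(t))-\Gamma\,t^2/\tau^2
$$
is continuous on $[-\tau,\tau]$. By \eqref{apriori} and \eqref{GS}, we have $\cF(\rho(t),S)\le(1+\gamma)\Gamma$ and $0\le\cG_S(\rho(t))\le\gamma\Gamma$ for all $t$. Hence $f(\pm\tau)\le2\gamma\Gamma<f(0)$, and $f$ attains its maximum at an interior point $t_*$. At that time,
$$
\cF(\rho(t_*),S)\ge f(0)-\gamma\Gamma\ge(1-2\gamma)\Gamma .
$$
So Proposition \ref{P:virial} applies to $u(t_*)$ and provides a weight $\Phi$. By \eqref{support}, the $C^2$ function
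$$
t\mapsto\int\Phi\rho(t)-\Gamma t^2/\tau^2
$$
also has a maximum at $t_*$. Therefore, at time $t_*$,
$$
\frac{4s}NK\le\cV[\Phi]\le\frac{2\Gamma}{\tau^2}\preceq s^4\preceq s^{3/2}K,
$$
where the last inequality is (4) of Proposition \ref{P:structure}. It also shows that $K>0$, so we have a contradiction for small $s$.
\end{proof}

\section{Boundedness and blow-up}\label{S:proofs}

\subsection{Proof of Theorem \ref{T:univ}}
Write $M=M[u]$ and $E=E[u]$. The quantities $M\omega^s$ and $\|\nabla u(t_0)\|_{L^2}^2/(M\omega)$ are scale-invariant. We may thus assume $t_0=0$ and $\omega=s^5$. Then
$$
M\le As^{-5s}\le2A,\qquad E\le M\omega\le s^4,\qquad T\ge s^{-5}.
$$
For $k\ge0$ let
$$
L_k=\lambda^{-k},\qquad T_k=T-\tau\sum_{j=1}^kL_j^2>0,\qquad\Gamma_k=\max\big((1-\gamma)^kA^3,A^{-1}\big).
$$
We claim that
\begin{equation}\label{induct}
\cF\big(\rho(t)_{L_k}\big)\le\Gamma_k\qquad\text{for }|t|\le T_k .
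\end{equation}
For $k=0$, \eqref{Zfacts} gives $\cF(\rho(t))\le M+CM^r\le A^3$. Assume \eqref{induct} at rank $k-1$, and let $|t|\le T_k$. The solution
$$
(x,t')\mapsto L_k^{2/(p-1)}u(L_kx,t+L_k^2t'),\qquad|t'|\le\tau,
$$
has energy $L_k^{2-2s}E\le s^4$. Since $(\rho_{L_k})_\lambda=\rho_{L_{k-1}}$, it satisfies the assumptions of Proposition \ref{P:decay} with $\Gamma=\Gamma_{k-1}$. This proves \eqref{induct} at rank $k$.

Let $k_0=\lceil4\gamma^{-1}\log A\rceil$ and $L=L_{k_0}$. For $k\ge k_0$ we have $Z_\tau(\rho(0)_{L_k})\le A^{-1}$. The heat kernel at time $\tau$ is at least $C^{-1}\tau^{-N/2}$ on $B(0,2\sqrt\tau)$. Hence $\rho(0)_{L_k}$ has mass at most $CA^{-1/r}$ in every ball of radius $1$. As $\lambda^{2s}\le2$ and $r\le2$, we deduce
$$
\int_{B(y,\ell)}\rho(0)\le CA^{-1/2}\ell^{2s}\qquad\text{for all }y\in\R^N,\ 0<\ell\le L .
$$
Take cutoffs $\psi_i$ supported in balls of radius $L$ with bounded overlap, such that $|\nabla\psi_i|\le C/L$ and the sets $\{\psi_i=1\}$ cover $\R^N$. Applying \eqref{GN} to each $\psi_iu(0)$ and summing, we get at $t=0$
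$$
P\le CA^{-(p-1)/4}\big(K+ML^{-2}\big)\le\tfrac12\big(K+ML^{-2}\big).
$$
Since $K\le2E+P$, it follows that
$$
K\le4E+ML^{-2}\le\big(4+s^{-5}\lambda^{2k_0}\big)M\omega .
$$
Finally, $\log\lambda^{2k_0}\le Cs^{-3/4}\log^2(1/s)$, which gives \eqref{univ} for small $s$.\qed

\subsection{Proof of Theorem \ref{T:dich}}
For Part 1, apply Theorem \ref{T:univ} with $t_0=T=t$. For large $t$, the condition $M\omega^s\le A$ holds by assumption.

For Part 2, $T_+(u)<\infty$ implies \eqref{crit}, because the gradient tends to infinity. For the converse, rescale so that $\|\nabla u_0\|_{L^2}^2=M$. Then $M=\Theta[u_0]<A/2$.

The standard contraction argument \cite[Chapter 4]{Ca03} shows that $u$ exists on $[-T,T]$, with $T=C^{-1}A^{-C}\le1$. The constants are uniform for $0<s\le\frac14$, since the Strichartz pair with space exponent $p+1$ stays in a compact set of non-endpoint pairs.

Since $E/M\le\frac12$, this value of $T$ gives $\omega=1/T$, and
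$$
M\omega^s\le\tfrac A2(CA^C)^s\le A .
$$
If $t\ge0$ and $t+T<T_+(u)$, Theorem \ref{T:univ} yields
$$
\|\nabla u(t)\|_{L^2}^2\le\exp(s^{-4/5})\,CA^CM\le e^{1/s}\|\nabla u_0\|_{L^2}^2 .
$$
So \eqref{crit} at time $t$ forces $T_+(u)\le t+T\le t+1$. Undoing the scaling gives the stated bound on $T_+(u)$.\qed

\subsection{Proof of Corollary \ref{C:three}}
The set $\cO_{sc}$ is open by the long-time perturbation theory; see \cite{FXC,Gu}. By the continuity of the flow, \eqref{crit} is an open condition on $u_0$. Hence $\cO_{Bup}$ is open by Part 2 of Theorem \ref{T:dich}. The remaining data form a relatively closed set, and their solutions are bounded because \eqref{crit} fails for them. Finally, a connected set that meets two disjoint open sets cannot be contained in their union.\qed

\section{Examples}\label{S:examples}

\subsection{Gaussian initial data}
Consider $u_0=b\,e^{-|x|^2/2}$ with $b\ge0$. Up to scaling, this is the family tested in \cite{HPR,DR}. We have
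$$
\Theta[u_0]=\pi^{N/2}(N/2)^{s}\,b^2,
$$
and $E[u_0]<0$ exactly when $b>b_0$, where $b_0^{p-1}=\frac N2q^{1+N/2}$. The number $b_0$ stays bounded as $s\to0$. So for small $s$, the data with $0\le b\le2b_0$ all lie in $\cO$.

Small amplitudes scatter, and the amplitude $2b_0$ blows up by Theorem \ref{T:known}. Let $b_*$ be the smallest amplitude that does not scatter; it exists because $\cO_{sc}$ is open. The corresponding datum is a limit of scattering data, so it cannot lie in the open set $\cO_{Bup}$. By Corollary \ref{C:three}, \emph{the solution with amplitude $b_*$ is global, bounded in $H^1$, and does not scatter}. Since the datum is real, this holds in both time directions.

\subsection{Many solitons}
Let $u_0$ be a sum of $k$ widely separated translates of $Q$, with arbitrary phases. Then $\Theta[u_0]$ is close to $k\,\Theta[Q]$, and $\ME$ is close to $k^{1/s}$. If $k\le C^{-1}s^{-\theta}$, a whole $H^1$ neighborhood of $u_0$ lies in $\cO$. In this neighborhood, whatever the collisions between the solitons, a solution either blows up in finite positive time or satisfies
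$$
\|\nabla u(t)\|_{L^2}^2\le e^{1/s}\|\nabla u(0)\|_{L^2}^2\qquad\text{for all }t\ge0 .
$$

\end{document}
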